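\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Decomposable polynomial inequalities]{On inhomogeneous norm inequalities and decomposable polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1990 Schmidt conjectured a bound, independent of the coefficients, for the number of solutions of a norm form inequality, and in 2001 Thunder proved it. We treat the inhomogeneous problem. For every decomposable polynomial we bound the number of solutions outside infinite families, independently of the coefficients, with an exponent which is best possible whenever the inequality always has finitely many solutions. For norm polynomials we prove an asymptotic formula with a uniform error term. We also find the average number of solutions of a unit equation in any number of unknowns, and we sharpen an estimate of Fr\k{a}czyk and Szumowicz.
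\end{abstract}

\subjclass[2020]{Primary 11D75; Secondary 11D45, 11D57, 11D61}
\keywords{decomposable polynomials, norm polynomials, unit equations}

\maketitle

\section{Introduction}

Let $P$ be a polynomial of degree $d$ in $\mathbf X=(X_1,\dots,X_n)$ with integer coefficients. We call $P$ \emph{decomposable} if
$$
P(\mathbf X)=c\,\ell_1(\mathbf X)\cdots\ell_d(\mathbf X),
$$
where $c\neq0$ and $\ell_1,\dots,\ell_d$ are polynomials of degree one with complex coefficients. Let $L_i$ be the homogeneous part of degree one of $\ell_i$, so that $F=cL_1\cdots L_d$ is the leading form of $P$. We always suppose that $n$ of the forms $L_i$ are linearly independent, since otherwise a unimodular substitution removes a variable. In particular $n\le d$. For a real number $m\ge1$ we study the inequality
\begin{equation}\label{ineq}
0<|P(\bx)|\le m,\qquad \bx\in\Z^n,
\end{equation}
and we write $V_P(m)$ for the volume of the set of $\bx$ in $\R^n$ with $|P(\bx)|\le m$. Subscripts to $\ll$ and $O$ list the quantities on which the implied constant may depend.

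Much is known when $P$ is a form. In 1933 Mahler \cite{M} showed that, for an irreducible binary form of degree at least $3$, the number of solutions is asymptotic to $V_P(m)$. Schmidt \cite{S1} characterized the norm forms for which \eqref{ineq} always has finitely many solutions, and in 1990 \cite{S2} he conjectured that their number is then $O_{n,d}(m^{n/d})$. After progress by Evertse \cite{E}, this was proved in 2001 by Thunder \cite{T1}, for all decomposable forms of finite type; see also \cite{T2}. In 2024 Stewart \cite{St} obtained the bound $O_{n,d}(m^{1/d+(n-1)/(d-d_F)})$ for a larger class of forms with $V_F(1)$ finite. Here $d_F$ is the greatest number of linear factors which vanish at a non-zero integer point.

For inhomogeneous $P$ the equation $P(\bx)=b$ was studied by Evertse, Ga\'al and Gy\H ory \cite{EGG} in 1989 and by B\'erczes and Gy\H ory \cite{BG} in 2002. Summing a bound for this equation over $|b|\le m$ cannot give less than $m$, and we know of no counterpart of Thunder's theorem for such polynomials. The answer must differ from the homogeneous one. For instance, as Evertse, Moree, Stewart and Tijdeman \cite{EMST} point out, a norm polynomial equation has finitely many solutions even if its leading form is degenerate.

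One inhomogeneous inequality has been examined closely. Let $\K$ be a number field of degree $g$ and unit rank $r$, write $N$ for the norm from $\K$ to $\Q$, and let $\alpha$ be a non-zero integer of $\K$. For $q\ge2$ let $R_q(\alpha,m)$ be the number of $q$-tuples of integers of $\K$ with
\begin{equation}\label{sum}
\xi_1+\dots+\xi_q=\alpha,\qquad |N(\xi_1\cdots\xi_q)|\le m,
\end{equation}
for which no non-empty subsum vanishes. Put $A=|N(\alpha)|$. In their work on a question of Bhargava, Fr\k{a}czyk and Szumowicz \cite{FS} proved that if $g\ge2$ and $1\le X\le A$ then
\begin{equation}\label{FS}
R_2(\alpha,X^2)\ll_\K X^{1+\kappa}A^{-\kappa}+(\log 2X)^{2r}+\log^+\log^+\log^+\log A,
\end{equation}
where $\kappa=\min\{1/(2g(g-1)),1/(4g-1)\}$.

We shall deal with all decomposable polynomials. Let $\bx$ be an integer point with $P(\bx)\ne0$. We say that $\bx$ \emph{belongs to a family} if there are non-zero complex numbers $\varepsilon_1,\dots,\varepsilon_d$ and distinct integer points $\bx_k$, for $k\in\Z$, such that
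\begin{equation}\label{family}
\ell_i(\bx_k)=\varepsilon_i^k\ell_i(\bx)\qquad(1\le i\le d,\ k\in\Z).
\end{equation}
Otherwise $\bx$ is \emph{isolated}. Let $N_P(m)$ be the number of isolated solutions of \eqref{ineq}. In \eqref{family} the positive integers $|P(\bx_k)|$ form a two-sided geometric progression, so they are all equal. Hence if \eqref{ineq} has finitely many solutions then $N_P(m)$ counts all of them.

For a subspace $W$ of $\Q^n$ let $d_W$ be the number of indices $i$ for which $L_i$ is not identically zero on $W$. Put
$$
a_P=\max_{W\ne0}\frac{\dim W}{d_W}\qquad\text{and, if }n\ge2,\qquad b_P=\max_{W\ne0,\,\Q^n}\frac{\dim W}{d_W}.
$$

\begin{thm}\label{T1}
Let $P$ be a decomposable polynomial of degree $d$ in $n$ variables with integer coefficients. Then, for $m\ge1$,
$$
N_P(m)\ll_d m^{a_P}(\log 2m)^{n-1}.
$$
\end{thm}

On a suitable integer translate of $W$ the polynomial $P$ is non-zero and has degree $d_W$. Thus \eqref{ineq} has $\gg_P m^{a_P}$ solutions for large $m$, and the exponent $a_P$ is best possible for every $P$ for which \eqref{ineq} always has finitely many solutions. The example $X_1\cdots X_n$ shows that the exponent $n-1$ cannot be lowered in general.

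When $b_P<n/d$ we can also find the exact power of the logarithm; we do not determine it when $b_P\ge n/d$. Let $r_P$ be the largest integer $r$ such that $\R^n$ is a direct sum of $r+1$ non-zero subspaces with each $L_i$ vanishing on all but one of them.

\begin{thm}\label{T2}
Let $P$ be as in Theorem \ref{T1} with $n\ge2$. Suppose that $b_P<n/d$ and that $P$ has an isolated point. Then, for $m\ge1$,
\begin{equation}\label{error}
|N_P(m)-V_P(m)|\ll_d m^{b_P}(\log 2m)^{n-1}
\end{equation}
and
\begin{equation}\label{upper}
N_P(m)+V_P(m)\ll_d m^{n/d}(\log 2m)^{r_P}.
\end{equation}
\end{thm}

\begin{thm}\label{T3}
Under the hypotheses of Theorem \ref{T2} there is a positive number $C_F$, depending only on the leading form of $P$, such that
$$
N_P(m)\sim C_F\,m^{n/d}(\log m)^{r_P}\qquad\text{as }m\to\infty.
$$
\end{thm}

The value of $C_F$ is given in \eqref{const}. For a form with an isolated point and with $V_F(1)$ finite, \eqref{upper} reads $N_F(m)\ll_d m^{n/d}$; see the end of Section 7. This recovers Thunder's bound and replaces Stewart's exponent by $n/d$.

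For norm polynomials we obtain the inhomogeneous analogue of Schmidt's conjecture, with no condition of non-degeneracy.

\begin{cor}\label{C4}
Let $n\ge2$ and let $\alpha_0,\dots,\alpha_n$ be integers of a number field $\K$ of degree $d$ which are linearly independent over $\Q$. Put $M=\Q\alpha_1+\dots+\Q\alpha_n$, let $r$ be the unit rank of the field $\mathbb J=\{\beta\in\K:\beta M\subseteq M\}$, and let
$$
P=N_{\K/\Q}(\alpha_0+\alpha_1X_1+\dots+\alpha_nX_n).
$$
The number of solutions of \eqref{ineq} is
$$
V_P(m)+O_d\bigl(m^{(n-1)/d}(\log 2m)^{n-1}\bigr).
$$
It is $O_d(m^{n/d}(\log 2m)^r)$, and it is asymptotic to $C_Fm^{n/d}(\log m)^r$ as $m\to\infty$.
\end{cor}

We next return to \eqref{sum}, with $\K$, $g$, $r$, $\alpha$ and $A$ as they were there.

\begin{cor}\label{C5}
Suppose that $(q-1)g\ge2$. Then, for $m\ge1$,
$$
R_q(\alpha,m)\ll_{q,g}m^{1-1/q}(\log 2m)^r.
$$
For fixed $\alpha$ we have $R_q(\alpha,m)\sim Cm^{1-1/q}(\log m)^r$ as $m\to\infty$, where $C>0$ depends only on $\K$ and $q$.
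\end{cor}

Observe that $R_q(\alpha,m)$ is the total number of solutions in units, without vanishing subsums, of the equations $\beta_1u_1+\dots+\beta_qu_q=\alpha$, where each $\beta_i$ runs through the non-zero integers of $\K$ modulo units and $|N(\beta_1\cdots\beta_q)|\le m$. Thus Corollary \ref{C5} gives the average number of solutions of these equations. For two terms we also find the dependence on $\alpha$.

\begin{thm}\label{T6}
For $m\ge1$,
$$
R_2(\alpha,m)\ll_g\min\Bigl(\frac mA,m^{1/2}\Bigr)\Bigl(1+\Bigl|\log\frac m{A^2}\Bigr|\Bigr)^r+\Bigl(1+\frac{\log m}{\log(2+A/m)}\Bigr)^r.
$$
\end{thm}

Consequently \eqref{FS} holds for every $\kappa<1$, with $r$ in place of $2r$, without its last term, and with a constant depending only on $g$ and $\kappa$. For fixed $\K$ the first term in Theorem \ref{T6} is the true order of $R_2(\alpha,m)$ when $m\le A^2$ and $m/A$ is sufficiently large; see Section 9.

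The proofs have two parts. From a theorem of Evertse, Schlickewei and Schmidt \cite{ESS} we deduce that the vectors $(\log|\ell_i(\bx)|)_i$ attached to isolated solutions lie in boundedly many cubes of side $O_d(\log 2m)$. The notion of a family goes back to Schmidt \cite{S1}, and the use of unit equations attached to relations among the linear factors follows Evertse and Gy\H ory \cite{EG}. We then count the points at which each $|\ell_i|$ has a given order of magnitude. Here we use the successive minima of a body defined by rescaled linear forms, as Thunder does in Lemma 6 of \cite{T1}. We also need a device from Lemma 6 of Stewart \cite{St}, where the first minimum is bounded by means of a divisor of the form which does not vanish at a shortest vector. In Lemma \ref{minima} it is applied to each irreducible factor and to all of the minima.

In Sections 2 to 7 implied constants depend only on $d$ unless we indicate otherwise, and we write $a,b,r$ for $a_P,b_P,r_P$.

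\section{Relations among the linear factors}

We scale the $\ell_i$ so that the first non-zero coefficient of each $L_i$ is $1$. Write $P=P_1\cdots P_s$, where the $P_\nu$ have integer coefficients, are irreducible over $\Q$, and need not be distinct. Each $P_\nu$ is a rational multiple of the product of the distinct conjugates of one of the $\ell_i$. Hence the coefficients of the $\ell_i$ generate a Galois extension $\E\subset\C$ of $\Q$ of degree at most $d!$. We may let its Galois group $G$ act on $\{1,\dots,d\}$, with orbits $J_1,\dots,J_s$, so that
$$
\sigma(\ell_i)=\ell_{\sigma i},\qquad P_\nu=c_\nu\prod_{i\in J_\nu}\ell_i\quad(c_\nu\in\Q).
$$
The action of complex conjugation is written $i\mapsto\bar i$. We put $\ell_0=1$ and let $G$ fix the index $0$.

A \emph{circuit} is a minimal subset $I$ of $\{0,\dots,d\}$ such that the $\ell_i$ with $i\in I$ are linearly dependent. It carries a linear relation with non-zero coefficients in $\E$, unique up to a scalar. The \emph{blocks} of $P$ are the classes of the smallest equivalence relation under which any two members of a circuit are equivalent. The relations carried by circuits generate all linear relations. Therefore the space of polynomials of degree at most one is the direct sum of the spans of the blocks. The group $G$ permutes the blocks. We call $P$ \emph{degenerate} if $\sigma B\notin\{B,\bar B\}$ for some block $B$ and some $\sigma\in G$.

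\begin{lem}\label{average}
Suppose that $P$ is not degenerate. Let $R\ge0$ and let $u_1,\dots,u_d$ be real numbers with $u_{\bar i}=u_i$. Suppose that $|u_i-u_j|\le R$ whenever $i$ and $j$ are in the same block, and that $|\sum_{i\in J_\nu}u_i|\le R$ for each $\nu$. Then $|u_i|\le2R$ for each $i$.
\end{lem}

\begin{proof}
If $i$ lies in the block $B$ and in the orbit $J_\nu$ then $J_\nu\subseteq B\cup\bar B$. So $u_i$ differs by at most $R$ from the mean of the $u_j$ with $j\in J_\nu$.
\end{proof}

\begin{lem}\label{dichotomy}
If $P$ is degenerate then it has no isolated point. If $P$ is not degenerate then the points which belong to families lie in $O(1)$ proper affine subspaces of $\Q^n$.
\end{lem}

\begin{proof}
Suppose that $\sigma B\notin\{B,\bar B\}$ for some $\sigma$. The block containing $0$ is fixed by $G$, so it is not conjugate to $B$. The conjugates of $B$ correspond to the embeddings of the fixed field of the stabilizer of $B$. This field has at least two Archimedean places and so contains a unit $\varepsilon$ of infinite order. Put $\varepsilon_i=\tau(\varepsilon)$ if $i\in\tau B$ with $\tau\in G$, and put $\varepsilon_i=1$ for all other $i$.

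Since $\varepsilon_i$ is constant on blocks, $\ell_i\mapsto\varepsilon_i\ell_i$ defines an automorphism of the $\E$-space of polynomials of degree at most one. It fixes $1$ and commutes with $G$. Hence it is given by composition with an affine automorphism $\phi$ of $\Q^n$. View $\phi$ as a rational matrix of order $n+1$. Its eigenvalues are units, so its characteristic polynomial has integer coefficients and constant term $\pm1$. Therefore $\sum_{k\in\Z}\phi^k\Z^{n+1}$ is a lattice preserved by $\phi$. As $\phi$ permutes the finitely many sublattices of a given index, some power $\phi^e$ with $e\ge1$ preserves $\Z^{n+1}$. For any integer point $\bx$ with $P(\bx)\ne0$ the points $\phi^{ek}(\bx)$ then form a family.

Now suppose that $P$ is not degenerate and that \eqref{family} holds. Put $\varepsilon_0=1$ and $u_i=\log|\varepsilon_i|$. We have $u_{\bar i}=u_i$. Also $\sum_{i\in J_\nu}u_i=0$, because $|P_\nu(\bx_k)|\ge1$ for all $k\in\Z$. If $\varepsilon_i$ were constant on blocks then Lemma \ref{average} with $R=0$ would give $|\varepsilon_i|=1$ for all $i$. The distinct integer points $\bx_k$ would then be bounded, which is impossible.

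So there is a circuit $I$, with relation $\sum_{i\in I}\beta_i\ell_i=0$, on which $\varepsilon_i$ is not constant. We have $\sum_{i\in I}\beta_i\ell_i(\bx)\varepsilon_i^k=0$ for all $k$. By Vandermonde's determinant, a proper non-empty subsum of $\sum_{i\in I}\beta_i\ell_i$ vanishes at $\bx$. There are $O(1)$ such subsums, and by the minimality of circuits none is the zero polynomial.
\end{proof}

Let $T$ be an affine subspace of $\Q^n$ of dimension $n'\ge1$ which contains a solution of \eqref{ineq}. On identifying $T\cap\Z^n$ with $\Z^{n'}$, the restriction $P_T$ becomes a decomposable polynomial of degree at most $d$ with integer coefficients which satisfies our assumption on the rank. Its factors are proportional to the non-constant restrictions of the $\ell_i$. A family for $P_T$ is a family for $P$, so the isolated points of $P$ in $T$ are isolated for $P_T$.

\section{Bounds from unit equations}

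For a tuple $\bz=(z_1,\dots,z_k)$ of algebraic numbers let $h(\bz)$ be the absolute logarithmic Weil height of $(1:z_1:\dots:z_k)$. Tuples are multiplied coordinatewise.

\begin{lem}\label{ESS}
Let $k\ge2$ and let $\Gamma$ be a subgroup of $(\overline\Q{}^*)^k$ of finite rank $\varrho$. There is a positive number $\epsilon$, depending only on $k$, such that the solutions of $y_1+\dots+y_k=1$ with
$$
\by=\mathbf g\bz,\qquad\mathbf g\in\Gamma,\quad\bz\in(\overline\Q{}^*)^k,\quad h(\bz)\le\epsilon(1+h(\mathbf g)),
$$
lie in $O_{k,\varrho}(1)$ proper linear subspaces of $\overline\Q{}^k$.
\end{lem}

\begin{proof}
See Theorem 2.1 of \cite{ESS}, where both constants are explicit. The group $\Gamma$ need not be finitely generated.
\end{proof}

\begin{lem}\label{generic}
There is a union $Z_P$ of $O(1)$ proper affine subspaces of $\Q^n$ with the following property. If $m\ge1$, if $\bx$ and $\by$ are solutions of \eqref{ineq} outside $Z_P$, and if $i$ and $j$ are in the same block, then
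$$
\log\Bigl|\frac{\ell_i(\by)}{\ell_i(\bx)}\Bigr|-\log\Bigl|\frac{\ell_j(\by)}{\ell_j(\bx)}\Bigr|=O(\log 2m).
$$
\end{lem}

\begin{proof}
Let $\mathfrak c_i$ be the fractional ideal of $\E$ generated by the coefficients of $\ell_i$. Let $H$ be the class number of $\E$ and write $\mathfrak c_i^H=(\gamma_i)$. Let $\Gamma_0$ consist of the algebraic numbers which have a positive power in the group generated by $\gamma_1,\dots,\gamma_d$ and the units of $\E$. Its rank is at most $d!+d$. We claim that for each solution $\bx$ of \eqref{ineq} and each $i$ we can write
\begin{equation}\label{split}
\ell_i(\bx)=g_iz_i,\qquad g_i\in\Gamma_0,\quad h(z_i)\le\log 2m.
\end{equation}

This is clear for $i=0$. For $i\ge1$ we have $(\ell_i(\bx))=\mathfrak c_i\mathfrak a_i$ with $\mathfrak a_i$ integral. By Gauss's lemma $c\,\mathfrak c_1\cdots\mathfrak c_d$ is integral, so $\mathfrak a_i$ divides $P(\bx)$. Thus $\xi=\ell_i(\bx)^H/\gamma_i$ is an integer of $\E$ whose norm is at most $m^{H[\E:\Q]}$ in absolute value. By Dirichlet's unit theorem there is a number $C_\E\ge1$ such that, for each $e\ge1$, we have $\xi^e=u\xi'$ with $u$ a unit and with all conjugates of $\xi'$ at most $C_\E m^{He}$ in absolute value. Let $z_i$ be an $He$-th root of $\xi'$. Then $\ell_i(\bx)/z_i\in\Gamma_0$ and $h(z_i)\le\log m+(\log C_\E)/(He)$. Taking $e$ large gives \eqref{split}.

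Consider a circuit $\{i_0,\dots,i_k\}$ with relation $\ell_{i_0}=\beta_1\ell_{i_1}+\dots+\beta_k\ell_{i_k}$, and put $y_j=\beta_j\ell_{i_j}(\bx)/\ell_{i_0}(\bx)$. It is enough to show that
\begin{equation}\label{ratio}
\log|y_j|=O(\log 2m)\qquad(1\le j\le k)
\end{equation}
for $\bx$ outside $O(1)$ proper affine subspaces which do not depend on $m$. Indeed, the $\beta_j$ cancel when two solutions are compared, there are $O(1)$ circuits, and two members of a block are joined by a chain of at most $d$ circuits.

If $k=1$ then $y_1=1$. Let $k\ge2$, let $\Gamma_1$ be generated by $\Gamma_0$ and $\beta_1,\dots,\beta_k$, and put $\Gamma=\Gamma_1^k$. By \eqref{split}, $(y_1,\dots,y_k)=\mathbf g\bz$ with $\mathbf g\in\Gamma$ and $h(\bz)\le2k\log 2m$. If $h(\bz)>\epsilon(1+h(\mathbf g))$ then $h(y_j)\ll\log 2m$, and \eqref{ratio} follows from $|\log|y_j||\le[\E:\Q]h(y_j)$. Otherwise, by Lemma \ref{ESS}, $\bx$ is a zero of one of $O(1)$ fixed non-trivial linear combinations of $\ell_{i_1},\dots,\ell_{i_k}$. These $k$ polynomials are linearly independent, so the rational zeros of each combination lie in a proper affine subspace.
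\end{proof}

By a cube we mean a cube in $\R^d$ with edges parallel to the axes.

\begin{lem}\label{cluster}
As $\bx$ runs through the isolated solutions of \eqref{ineq}, the vectors $(\log|\ell_1(\bx)|,\dots,\log|\ell_d(\bx)|)$ lie in $O(1)$ cubes of side $O(\log 2m)$.
\end{lem}

\begin{proof}
We use induction on $n$. By Lemma \ref{dichotomy} we may suppose that $P$ is not degenerate. Let $\bx$ and $\by$ be solutions outside $Z_P$ and put $u_i=\log|\ell_i(\by)/\ell_i(\bx)|$. Since $|P_\nu(\bx)|$ and $|P_\nu(\by)|$ lie in $[1,m]$, we have $|\sum_{i\in J_\nu}u_i|\le\log m$. Lemmas \ref{generic} and \ref{average} give $u_i=O(\log 2m)$. So one cube suffices for the solutions outside $Z_P$.

Let $T$ be one of the subspaces making up $Z_P$, and suppose that it contains a solution. If $T$ is a point, as it is when $n=1$, one more cube suffices. Otherwise we apply the inductive hypothesis to $P_T$. The $\ell_i$ which do not give factors of $P_T$ are constant on $T$, and the result follows.
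\end{proof}

\section{Cells and successive minima}

For $t=(t_1,\dots,t_d)$ in $\Z^d$ define the \emph{cell} $D_t$ and the symmetric convex body $C_t$ by
\begin{align*}
D_t&=\{\bx\in\R^n:e^{t_i}\le|\ell_i(\bx)|<e^{t_i+1}\text{ for }1\le i\le d\},\\
C_t&=\{\bz\in\R^n:|L_i(\bz)|\le e^{t_i}\text{ for }1\le i\le d\}.
\end{align*}
From now on we consider only those $t$ for which $D_t$ is not empty. Put $M_t=|c|e^{t_1+\dots+t_d}$, so that $M_t\le|P|<e^dM_t$ on $D_t$. Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $C_t$ with respect to $\Z^n$, and choose linearly independent integer points $\bz_j\in\lambda_jC_t$. Put
$$
\Pi_t=\prod_{j=1}^n\max(1,\lambda_j^{-1}),\qquad\Pi_t'=\prod_{j=1}^{n-1}\max(1,\lambda_j^{-1}),\qquad\rho_t=\lambda_nM_t^{1/d}.
$$

\begin{lem}\label{cells}
Let $\theta\ge1/d$ and $R\ge1$. The sum of $M_t^\theta$ over those $t$ in a given cube of side $R$ for which $M_t\le m$ is $O(m^\theta R^{n-1})$.
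\end{lem}

\begin{proof}
The numbers $M_t$ lie in a geometric progression with ratio $e$. So it is enough to show that $O(R^{n-1})$ of the $t$ in the cube have a given sum $t_1+\dots+t_d$.

Take $\bx\in D_t$. Among the $n$-tuples of linearly independent forms $L_{i_1},\dots,L_{i_n}$ choose one which minimizes
$$
\frac{|\ell_{i_1}(\bx)\cdots\ell_{i_n}(\bx)|}{|\det(L_{i_1},\dots,L_{i_n})|}.
$$
There are $O(1)$ such $n$-tuples, so we may regard it as fixed. Write $\ell_i=c_{i0}+\sum_{j=1}^nc_{ij}\ell_{i_j}$. Replacing $L_{i_j}$ by $L_i$ multiplies the determinant by $c_{ij}$. Hence $|c_{ij}\ell_{i_j}(\bx)|\le|\ell_i(\bx)|$ for $j\ge1$, and then $|c_{i0}|\le(n+1)|\ell_i(\bx)|$. With $\log0=-\infty$, it follows that
$$
t_i=\max\bigl(\log|c_{i0}|,\ t_{i_1}+\log|c_{i1}|,\dots,\ t_{i_n}+\log|c_{in}|\bigr)+O(1).
$$
Each maximum is a non-decreasing function of $t_{i_n}$, and for $i=i_n$ it equals $t_{i_n}$. Thus $t_{i_1},\dots,t_{i_{n-1}}$ and the sum $t_1+\dots+t_d$ determine $t_{i_n}$, and then $t$, up to $O(1)$ possibilities.
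\end{proof}

\begin{lem}\label{points}
We have $\vol D_t\ll(\lambda_1\cdots\lambda_n)^{-1}$. Let $S$ be the set of $\bx$ in $D_t$ with $|P(\bx)|\le m$. The number of integer points in $S$ is $O(\Pi_t)$ and is also $\vol S+O(\Pi_t')$. A proper affine subspace contains $O(\Pi_t')$ of them.
\end{lem}

\begin{proof}
There is a basis $\bw_1,\dots,\bw_n$ of $\Z^n$ with $\bw_j\in j\lambda_jC_t$, and $\vol C_t\le2^n/(\lambda_1\cdots\lambda_n)$; see Chapters V and VIII of \cite{C}. If $\bz=\sum u_j\bw_j$ is in $C_t$ then $C_t$ contains the convex hull of $\pm\bz$ and the points $\pm\bw_i/(i\lambda_i)$ with $i\ne j$. Comparing volumes gives $|u_j|\ll\lambda_j^{-1}$. The difference of two points of $D_t$ lies in $6C_t$. So, in this basis, $D_t$ lies in a box with sides $B_j\ll\lambda_j^{-1}$. This gives the bound for $\vol D_t$ and the bound $O(\Pi_t)$.

For each $j$ we have $\prod_{i\ne j}(1+B_i)\ll\Pi_t'$. Given a proper affine subspace, there is an axis such that each line parallel to it meets the subspace at most once. This proves the last assertion. Finally, every line meets $S$ in $O(1)$ intervals. As in Davenport \cite{D}, we replace summation by integration in one variable at a time. The error at the $j$-th step is $O(\prod_{i\ne j}(1+B_i))$.
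\end{proof}

\begin{lem}\label{minima}
\textup{(i)} If $D_t$ contains an integer point, or if $\lambda_n\le1$, then $\Pi_t\ll M_t^a$ and, when $n\ge2$, $\Pi_t'\ll M_t^b$.

\textup{(ii)} Let $n\ge2$ and put $\eta=n-db$. For every cell we have $\rho_t\gg1$ and
$$
\vol D_t\ll M_t^b\lambda_n^{-\eta}=M_t^{n/d}\rho_t^{-\eta}.
$$
\end{lem}

\begin{proof}
Let $W_j$ be the span of $\bz_1,\dots,\bz_j$, with $W_0=0$. Put $e_j=d_{W_j}-d_{W_{j-1}}$ and $\mu_j=-\log\lambda_j$. For given $j$ and $\nu$ the numbers $L_i(\bz_j)$ with $i\in J_\nu$ are conjugate, so all or none of them vanish. Let $j(\nu)$ be the least $j$ for which none vanishes. Then $e_j$ is the sum of $|J_\nu|$ over those $\nu$ with $j(\nu)=j$.

The leading form of $P_\nu$ takes a non-zero integer value at $\bz_{j(\nu)}$. Hence, for every $\bx$ in $D_t$,
$$
1\le|c_\nu|\prod_{i\in J_\nu}|L_i(\bz_{j(\nu)})|\le\lambda_{j(\nu)}^{|J_\nu|}|P_\nu(\bx)|,
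$$
that is,
\begin{equation}\label{factor}
|J_\nu|\,\mu_{j(\nu)}\le\log|P_\nu(\bx)|.
\end{equation}
Summing over $\nu$ we get
\begin{equation}\label{all}
\sum_{j=1}^ne_j\mu_j\le\log M_t+d.
\end{equation}
Under either hypothesis of (i), \eqref{all} remains true with $\mu_j^+=\max(\mu_j,0)$ in place of $\mu_j$. If $\lambda_n\le1$ then nothing changes. If $\bx$ is an integer point then the right side of \eqref{factor} is non-negative, so we may make the replacement there.

Suppose that $v_1\ge\dots\ge v_k\ge v_{k+1}=0$ and that $j\le\theta d_{W_j}$ for $j\le k$. By partial summation,
\begin{equation}\label{abel}
\sum_{j=1}^kv_j=\sum_{j=1}^kj(v_j-v_{j+1})\le\theta\sum_{j=1}^kd_{W_j}(v_j-v_{j+1})=\theta\sum_{j=1}^ke_jv_j.
\end{equation}
Part (i) follows on taking $v_j=\mu_j^+$ for $j\le k$, first with $(k,\theta)=(n,a)$ and then with $(k,\theta)=(n-1,b)$.

For (ii) take $v_j=\mu_j-\mu_n$ and $(k,\theta)=(n-1,b)$. Since $e_1+\dots+e_n=d$, \eqref{all} and \eqref{abel} give
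$$
\sum_{j=1}^n\mu_j\le b\sum_{j=1}^ne_j(\mu_j-\mu_n)+n\mu_n\le b\log M_t+\eta\mu_n+O(1).
$$
The bound for the volume now follows from Lemma \ref{points}. Also \eqref{all} gives $d\mu_n\le\log M_t+d$, so $\rho_t\ge1/e$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Suppose that $D_t$ contains an isolated solution of \eqref{ineq}. Then $M_t\le m$ and, by Lemma \ref{cluster}, $t$ lies in one of $O(1)$ cubes of side $O(\log 2m)$. By Lemmas \ref{points} and \ref{minima} the cell contains $O(M_t^a)$ solutions. Since $a\ge1/d$, the theorem follows from Lemma \ref{cells}.

\section{Proof of Theorem \ref{T2}}

By Lemma \ref{dichotomy}, $P$ is not degenerate. We have $b\ge1/d$. Also $\eta=n-db$ is a positive rational number with denominator at most $d$, so $\eta\ge1/d$.

We first describe $r$. The form $F$ is itself a decomposable polynomial, with factors $L_1,\dots,L_d$. One of its blocks is $\{0\}$, and we disregard it. For any other block $B$ of $F$ let $U_B$ be the set of common zeros in $\C^n$ of the $L_i$ with $i\notin B$. Then $\C^n$ is the direct sum of the $U_B$, and each $U_B+U_{\bar B}$ is defined over $\R$. This gives a decomposition of $\R^n$ of the kind used to define $r$. Conversely, in any such decomposition the members of a circuit are attached to the same summand, and so are $i$ and $\bar i$. Therefore there are exactly $r+1$ distinct sets $B\cup\bar B$. We call them $I_0,\dots,I_r$, and we write $\R^n=U_0\oplus\dots\oplus U_r$ for the corresponding decomposition.

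\begin{lem}\label{locate}
\textup{(i)} Let $\Lambda\ge1$. The $t$ with $M_t\le m$ and $\lambda_n\le\Lambda$ lie in $O(1)$ cubes of side $O(\log(2m\Lambda))$.

\textup{(ii)} Let $k\ge1$. If $\rho_t\le e^k$ and $\rho_{t'}\le e^k$, and if $i$ and $j$ are in the same set $I_v$, then $(t_i-t_i')-(t_j-t_j')=O(k)$.
\end{lem}

\begin{proof}
For any $\by_0$, a proper affine subspace contains at most $(K+1)^{n-1}$ of the points
\begin{equation}\label{grid}
\by_0+u_1\bz_1+\dots+u_n\bz_n,\qquad u_j\in\{0,1,\dots,K\}.
\end{equation}
So $K$ such subspaces cannot contain all of them.

For (i), take $\bx\in D_t$ and an integer point $\by_0$ in $\bx+n\lambda_nC_t$. By Lemma \ref{dichotomy} there is an isolated point $\by$ of the form \eqref{grid} with $K=O(1)$. It satisfies $|\ell_i(\by)|\ll\Lambda e^{t_i}$, so $1\le|P(\by)|\ll\Lambda^dm$. The numbers $\log|\ell_i(\by)|-t_i$ are at most $\log\Lambda+O(1)$. Their sum is $\log(|P(\by)|/M_t)$, which is at least $-\log m$. Hence each is $O(\log(2m\Lambda))$. Now apply Lemma \ref{cluster} with $O(\Lambda^dm)$ in place of $m$.

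For (ii), take $\by_0=\mathbf 0$ and choose $\by$ in \eqref{grid}, with $K=O(1)$, such that $F(\by)\ne0$ and $\by\notin Z_F$. Then $|L_i(\by)|\ll\lambda_ne^{t_i}$, so $1\le|F(\by)|\ll e^{dk}$. The numbers
$$
\log|L_i(\by)|-t_i+\tfrac1d\log M_t
$$
are at most $k+O(1)$ and have the non-negative sum $\log|F(\by)|$. Hence each is $O(k)$. Choose $\by'$ for $t'$ in the same way and apply Lemma \ref{generic} to $F$, $\by$ and $\by'$. As $|L_{\bar i}|=|L_i|$ on $\R^n$, the result follows.
\end{proof}

Let $\mathcal T_0$ be the set of $t$ with $M_t\le m$ and $\lambda_n\le1$, and let $\mathcal T_1$ be the set of $t$ with $M_t\le m$ and $\lambda_n>1$. The corresponding cells cover the region $0<|P|\le m$. Put
$$
\Delta=m^b(\log 2m)^{n-1}.
$$

Let $t\in\mathcal T_0$. By Lemmas \ref{dichotomy}, \ref{points} and \ref{minima}(i), the number of isolated solutions in $D_t$ differs by $O(M_t^b)$ from the volume of the part of $D_t$ where $|P|\le m$. By Lemma \ref{locate}(i) with $\Lambda=1$ and Lemma \ref{cells}, these errors add up to $O(\Delta)$.

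If $t\in\mathcal T_1$ then $\Pi_t=\Pi_t'$. So if $D_t$ contains an isolated solution it contains $O(M_t^b)$ of them. By Lemmas \ref{cluster} and \ref{cells} there are $O(\Delta)$ such solutions in all. To bound the volume of these cells we group them according to the integer $k\ge1$ with $e^{k-1}<\lambda_n\le e^k$. Lemmas \ref{minima}(ii), \ref{locate}(i) and \ref{cells} give
\begin{equation}\label{tail}
\sum_{t\in\mathcal T_1}\vol D_t\ll\sum_{k\ge1}e^{-\eta k}m^b(k+\log 2m)^{n-1}\ll\Delta.
\end{equation}
Thus $V_P(m)$ is finite and \eqref{error} holds.

Next let $k\ge1$ and consider the $t$ in $\mathcal T_0$ with $\rho_t\le e^k$ and with a given sum $t_1+\dots+t_d$. Select one index from each of $I_1,\dots,I_r$. By Lemma \ref{locate}(i) there are $O((\log 2m)^r)$ possibilities for the selected coordinates of $t$. By Lemma \ref{locate}(ii) these coordinates, together with the sum, determine every coordinate to within $O(k)$. So there are $O(k^d(\log 2m)^r)$ such $t$. Let $\mathcal T_{0,k}$ be the set of $t$ in $\mathcal T_0$ for which $k$ is the least positive integer with $\rho_t\le e^k$. Using Lemma \ref{minima}(ii) and summing over the values of $M_t$, we find that
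\begin{equation}\label{layers}
\sum_{t\in\mathcal T_{0,k}}\vol D_t\ll k^de^{-\eta k}m^{n/d}(\log 2m)^r.
\end{equation}
Since $n/d-b\ge1/d^2$, we have $\Delta\ll m^{n/d}$. Summing \eqref{layers} over $k$ and using \eqref{tail} and \eqref{error}, we obtain \eqref{upper}.

\section{Proof of Theorem \ref{T3}}

Put $\theta=n/d$. By \eqref{error} it is enough to prove the asymptotic formula for $V_P(m)$.

The group $G$ is transitive on the blocks of $F$. Otherwise the spaces $U_B$ could be grouped to give $\Q^n=W\oplus W'$ with $W$ and $W'$ non-zero and $d_W+d_{W'}=d$, contrary to $b<\theta$. Hence all the blocks have the same size, all the $U_B$ have the same dimension, and $\dim U_v=\theta|I_v|$.

Write $\bx=\bw_0+\dots+\bw_r$ with $\bw_v\in U_v$, and put $Q_v=\prod_{i\in I_v}\ell_i$ and $F_v=\prod_{i\in I_v}L_i$. Then $P(\bx)=c\prod_vQ_v(\bw_v)$. Choose Haar measures on the $U_v$ whose product is Lebesgue measure on $\R^n$, and let $\omega_v\in(0,\infty]$ be the measure of $\{\bw\in U_v:|F_v(\bw)|\le1\}$. We shall prove the formula with
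\begin{equation}\label{const}
C_F=\frac{\theta^r}{r!}\,|c|^{-\theta}\omega_0\cdots\omega_r.
\end{equation}

Suppose first that $\ell_1,\dots,\ell_d$ have a common zero. It is unique, hence rational, and $P$ is a translate of $F$ with the same blocks. Since $P$ is not degenerate, transitivity gives $r=0$. So $V_P(m)=\omega_0(m/|c|)^\theta$, and $\omega_0$ is finite by \eqref{upper}.

Now suppose that there is no common zero. Then for some block $B$ of $F$, and by transitivity for every one, the $\ell_i$ with $i\in B$ have no common zero. Hence $1$ is a linear combination of them, and
\begin{equation}\label{large}
\max_{i\in I_v}|\ell_i(\bw)|\gg_P\max(1,\|\bw\|)\qquad(\bw\in U_v),
\end{equation}
where $\|\cdot\|$ is the Euclidean norm. For $Y\ge1$ let $\Omega_v(Y)$ be the set of $\bw\in U_v$ with $|\ell_i(\bw)|\ge\max(1,\|\bw\|)/Y$ for all $i\in I_v$. Let $\Omega(Y)$ be the product of these sets.

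Apply Lemma \ref{locate}(ii) with one fixed $t'$. With \eqref{large} it shows that, for each $k$, all the cells with $\rho_t\le e^k$ lie in $\Omega(Y)$ for some $Y$ depending only on $k$ and $P$. Let $\epsilon>0$. By \eqref{tail} and \eqref{layers}, if $Y$ and $m$ are large enough then the part of the region $|P|\le m$ outside $\Omega(Y)$ has volume at most $\epsilon m^\theta(\log m)^r$.

Fix a large $Y$ and let $f_v(\tau)$ be the measure of $\{\bw\in\Omega_v(Y):|Q_v(\bw)|\le\tau\}$. This vanishes for small $\tau>0$. After division by $\tau^{1/|I_v|}$ these sets are uniformly bounded. As $\tau\to\infty$ their indicator functions then converge almost everywhere to that of
$$
\{\bw\in U_v:|F_v(\bw)|\le1\text{ and }|L_i(\bw)|\ge\|\bw\|/Y\text{ for }i\in I_v\}.
$$
Hence $f_v(\tau)\sim\omega_v(Y)\tau^\theta$, where $\omega_v(Y)>0$ is the measure of the last set.

If $f$ is non-decreasing, vanishes near $0$ and satisfies $f(\tau)\sim\omega\tau^\theta(\log\tau)^j$, then partial summation gives
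$$
\int_0^\infty f(T/\tau)\,df_v(\tau)\sim\frac{\theta\,\omega\,\omega_v(Y)}{j+1}\,T^\theta(\log T)^{j+1}\qquad(T\to\infty).
$$
Applying this $r$ times, we see that the part of the region $|P|\le m$ inside $\Omega(Y)$ has volume asymptotic to
$$
\frac{\theta^r}{r!}\,|c|^{-\theta}\omega_0(Y)\cdots\omega_r(Y)\,m^\theta(\log m)^r.
$$
As $Y\to\infty$ each $\omega_v(Y)$ increases to $\omega_v$, and the product remains bounded by \eqref{upper}. Thus $C_F$ is finite and the theorem follows.

We add the justification of our remark on forms. Let $F$ be a form with $n\ge2$ and $V_F(1)$ finite. Suppose that $W$ is a proper subspace of dimension $j\ge1$ with $jd\ge nD$, where $D=d_W$. Then $D<d$. Consider the points $\bw+\bz$, where $\bw$ is in the real span of $W$ with $R\le\|\bw\|<2R$, and $\bz$ is orthogonal to $W$ with $\|\bz\|\le\delta R^{-D/(d-D)}$. If $R\ge1$ and $\delta$ is small in terms of $F$, they satisfy $|F|\le1$. Their volume is $\gg_FR^{(jd-nD)/(d-D)}\ge1$, and summing over powers $R$ of $2$ gives a contradiction. Thus $b_F<n/d$. If $F$ has an isolated point then $r_F=0$, by the formula just proved and homogeneity.

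\section{Proofs of Corollaries \ref{C4} and \ref{C5}}

In Corollary \ref{C4} the factors of $P$ are, up to scalars, $\ell_\sigma=\sigma(\alpha_0)+\sum_j\sigma(\alpha_j)X_j$, where $\sigma$ runs through the embeddings of $\K$. We have $d_W=d$ for every $W\ne0$, so $b_P=(n-1)/d$.

We show that every integer point is isolated. Choose $\gamma\in\K$ such that $\gamma\alpha_0$ has trace $1$ and $\gamma\alpha_1,\dots,\gamma\alpha_n$ have trace $0$. If \eqref{family} holds then $\sum_\sigma\sigma(\gamma)\ell_\sigma(\bx)\varepsilon_\sigma^k=1$ for all $k$. Hence $\varepsilon_\sigma=1$ for some $\sigma$. But $\ell_\sigma$ is injective on $\Z^n$, so the $\bx_k$ are not distinct.

It remains to identify $r_P$. Identify $\K\otimes\C$ with $\C^d$ by means of the embeddings. Then $M\otimes\C$ is the set of vectors $(L_\sigma(\bz))_\sigma$ with $\bz\in\C^n$. The relation carried by a circuit is unique up to a scalar, so multiplication by a vector maps this space into itself exactly when the vector is constant on the blocks of $F$. On the other hand, the vectors with this property form $\mathbb J\otimes\C$. Hence the blocks correspond to the embeddings of $\mathbb J$, and $r_P$ is the unit rank of $\mathbb J$. Corollary \ref{C4} now follows from Theorems \ref{T2} and \ref{T3}.

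For Corollary \ref{C5} we express $\xi_1,\dots,\xi_{q-1}$ in an integral basis, put $\xi_q=\alpha-\xi_1-\dots-\xi_{q-1}$, and take $P=N(\xi_1\cdots\xi_q)$. Here $n=(q-1)g$ and $d=qg$, and the leading form does not depend on $\alpha$.

A non-zero subspace $W$ may be viewed as a $\Q$-subspace of the set of tuples in $\K^q$ with sum $0$. If exactly $j$ coordinates are not identically zero on $W$ then $d_W=jg$ and $\dim W\le(j-1)g$. Therefore $\dim W/d_W\le1-1/q$, with equality only for the whole space. So $b_P<n/d$. There is one block of $F$ for each embedding of $\K$, and so $r_P=r$.

If a solution belongs to a family then $\sum_i\varepsilon_{i,\sigma}^k\sigma(\xi_i)=\sigma(\alpha)$ for all $k$ and $\sigma$, and some $\varepsilon_{i,\sigma}$ differs from $1$. By Vandermonde's determinant a subsum of \eqref{sum} vanishes. Hence the solutions counted by $R_q(\alpha,m)$ are isolated, and they exist for large $m$. The remaining isolated solutions lie in fewer than $2^q$ proper affine subspaces $T$. By Theorem \ref{T1}, applied to the $P_T$, their number is $O_d(m^{b_P}(\log 2m)^{n-1})$. Corollary \ref{C5} now follows from Theorems \ref{T2} and \ref{T3}.

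\section{Proof of Theorem \ref{T6}}

In this section implied constants depend only on $g$. Let $|\cdot|_0,\dots,|\cdot|_r$ be the Archimedean absolute values of $\K$ which extend the usual one on $\Q$, and let $g_0,\dots,g_r$ be their local degrees.

Let $\beta_0,\dots,\beta_r$ be positive and put $B=\prod\beta_v^{g_v}$. The number of integers $\zeta$ of $\K$ with $|\zeta|_v\le\beta_v$ for all $v$ is
\begin{equation}\label{box}
O(1+B).
\end{equation}
To see this, cut the $v$-th interval or disc into pieces of diameter less than $\beta_v(1+B)^{-1/g}$. This can be done so as to divide the product into $O(1+B)$ parts. Two integers in the same part have a difference whose norm is less than $1$ in absolute value, and so they coincide.

Let $\xi$ be an integer of $\K$ with $0<|N(\xi(\alpha-\xi))|\le m$. Define integers $u_v$ by
$$
e^{u_v}|\alpha|_v\le\min(|\xi|_v,|\alpha-\xi|_v)<e^{u_v+1}|\alpha|_v.
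$$
At the cost of a factor $2^{r+1}$ we may prescribe, for each $v$, which of the two terms gives the minimum. Any two solutions $\xi$ and $\xi'$ then satisfy
\begin{equation}\label{diff}
|\xi-\xi'|_v\ll e^{\max(u_v,u_v')}|\alpha|_v.
\end{equation}
Put
$$
p=\sum_vg_v\max(u_v,0),\qquad p'=\sum_vg_v\max(-u_v,0),\qquad U=Ae^{p-p'}.
$$
The larger of $|\xi|_v$ and $|\alpha-\xi|_v$ is at least $\frac12e^{\max(u_v,0)}|\alpha|_v$. Hence $m\ge2^{-g}A^2e^{2p-p'}$. In particular $U\le2^gm/A$. Put $\ell=\lfloor\log(2^gm/A^2)\rfloor$. Then $j=\ell-2p+p'$ is a non-negative integer.

We first count the solutions with $U\ge1$. By \eqref{box} and \eqref{diff}, $O(U)$ of them have given $u_0,\dots,u_r$. For given $p$ and $p'$ there are $O((1+p+p')^r)$ choices of $u_0,\dots,u_r$. Further,
$$
p-p'=\ell-j-p=\tfrac12(\ell-j-p'),\qquad p+p'=3p-\ell+j=\tfrac12(\ell-j+3p').
$$
We may sum over the pairs $(j,p)$ or over the pairs $(j,p')$. Taking the better result, we find that the number of these solutions is
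$$
\ll A\min(e^\ell,e^{\ell/2})(1+|\ell|)^r,
$$
which gives the first term of the theorem.

Now consider the solutions with $U<1$, and put $\Theta=2+A/m$. For these $\Theta U\ll1$. As in Section 8, all solutions are isolated points of $N(\xi(\alpha-\xi))$. So by Lemma \ref{cluster} the vectors $(u_0,\dots,u_r)$ lie in $O(1)$ cubes of side $O(\log 2m)$ in $\R^{r+1}$. We can therefore divide the solutions into
$$
O\Bigl(\Bigl(1+\frac{\log m}{\log\Theta}\Bigr)^r\Bigr)
$$
sets, in each of which $u_1,\dots,u_r$ vary by at most $(\log\Theta)/g$. In such a set choose $\xi$ with $u_0$ largest. By \eqref{diff}, every member $\xi'$ satisfies $|\xi-\xi'|_v\ll\Theta^{1/g}e^{u_v}|\alpha|_v$ for all $v$. By \eqref{box} the set has $O(1+\Theta U)=O(1)$ members. This proves the theorem.

Finally we verify the lower bound mentioned in the introduction. Fix $\K$ and let $m\le A^2$. Every non-zero integer $\xi$ with $|N(\xi)|\le2^{-g}m/A$ and $|\xi|_v<|\alpha|_v$ for all $v$ is a solution. Let $\delta>0$ be sufficiently small in terms of $\K$. By Dirichlet's unit theorem, each non-zero principal ideal of norm at most $\delta m/A$ has $\gg_\K(1+\log(A^2/m))^r$ generators of this kind. If $m/A\ge1/\delta$ there are $\gg_\K m/A$ such ideals. In this range the second term in Theorem \ref{T6} is bounded by a constant multiple of the first, and so the first term is the true order of $R_2(\alpha,m)$.

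\end{document}
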